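\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{THM}{Theorem}[section]
\newtheorem{LEM}[THM]{Lemma}
\newtheorem{PROP}[THM]{Proposition}
\newtheorem{COR}[THM]{Corollary}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\Nil}{\Gamma\backslash G}

\begin{document}
\title{A prime number theorem for distal flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a subset $\cE$ of the circle, of Hausdorff dimension zero, with the following property. If a uniquely ergodic distal flow has polynomial complexity, continuous eigenfunctions and no nonzero eigenvalue in $\cE$, then all its orbits are equidistributed along the primes. This applies to Furstenberg's Lipschitz transformations of tori of any dimension, and to H\"older skew products on a circle and any nilmanifold. For weakly mixing cocycles over a rotation outside $\cE$, we also find the exact regularity required: the modulus of continuity $o(1/\log(1/\delta))$ suffices, and $O(1/\log(1/\delta))$ does not.
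\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}

Let $p$ run over the primes, and let $\pi(N)$ count those up to $N$. By a flow $(X,T)$ we mean a homeomorphism $T$ of a compact metric space $(X,d)$. Suppose that the flow is uniquely ergodic, with invariant probability measure $\rho$. We say that it \emph{satisfies the prime number theorem} if, for each $f\in C(X)$,
\begin{equation}\label{PNT}
\lim_{N\to\infty}\frac1{\pi(N)}\sum_{p\le N}f(T^px)=\int_X f\,\mathrm d\rho
\end{equation}
uniformly in $x\in X$. This is the problem about primes that stands behind Sarnak's M\"obius Disjointness Conjecture. Much less is known about it, because the usual criteria for M\"obius disjointness exploit the small prime factors of a typical integer. For cases of \eqref{PNT} and results towards it, see Vinogradov \cite{Vin}, Mauduit--Rivat \cite{MR}, Green--Tao \cite{GT12}, Sarnak--Ubis \cite{SU}, M\"ullner \cite{Mul}, and Kanigowski--Lema\'nczyk--Radziwi\l\l\ \cite{KLR}.

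A flow is \emph{distal} if $\inf_{n}d(T^nx,T^ny)>0$ for all $x\ne y$. Furstenberg \cite{Fur63} showed that a minimal distal flow is a tower of isometric extensions. The first nonlinear examples are the skew products
\begin{equation}\label{Anzai}
T_\varphi:(x,y)\mapsto(x+\alpha,\,y+\varphi(x))
\end{equation}
on $\T^2$, where $\T=\R/\Z$. Their M\"obius disjointness has been proved under decreasing regularity by Liu--Sarnak \cite{LS}, Wang \cite{Wan}, Huang--Wang--Ye \cite{HWY} and de Faveri \cite{dF}, among others. The work closest to ours is \cite{KLR}. It proves \eqref{PNT} for uniquely ergodic $T_\varphi$ with $\varphi$ analytic of mean zero, shows that continuity of $\varphi$ is not enough, and asks for the optimal smoothness.

Taller towers arise by iterating \eqref{Anzai}, or by taking a nilmanifold as the fibre. Huang, Liu and Wang \cite{HLW} obtained M\"obius disjointness for certain smooth skew products on a circle and the Heisenberg nilmanifold, and proposed the study of general cocycles and general nilmanifolds.

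\medskip

In this paper we treat the primes themselves, for towers of any height. We say that $(X,T)$ has \emph{polynomial complexity} if there is an integer $D\ge1$ such that, for each integer $L\ge2$, some set $X_L\subset X$ of at most $L^D$ points satisfies
\begin{equation}\label{net}
\min_{x'\in X_L}\ \max_{0\le h\le L}d(T^hx,T^hx')\le\frac1L\qquad(x\in X).
\end{equation}
We call $\beta\in\T$ an \emph{eigenvalue} if $g\circ T=e(\beta)g$ for some nonzero $g\in L^2(\rho)$. The flow has \emph{continuous eigenfunctions} if each such $g$ agrees almost everywhere with a continuous function. Our main result is the following.

\begin{THM}\label{main}
There is a set $\cE\subset\T$ of Hausdorff dimension zero with the following property. Let $(X,T)$ be a uniquely ergodic distal flow of polynomial complexity, with continuous eigenfunctions and with no nonzero eigenvalue in $\cE$. Then $(X,T)$ satisfies the prime number theorem.
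\end{THM}

The set $\cE$ is defined in terms of the primes alone. It contains the rationals, and if $\alpha\notin\cE$ then no nonzero multiple of $\alpha$ lies in $\cE$. No rate of equidistribution is assumed for the flow. In particular, one set of rotation numbers serves for all the transformations introduced by Furstenberg in \cite{Fur61}.

\begin{COR}\label{torus}
Let $\alpha\notin\cE$ and $n\ge2$. For $2\le j\le n$, let $\varphi_j:\T^{j-1}\to\T$ be Lipschitz, and of nonzero degree in its last variable. Then the map
\begin{equation}\label{Furst}
(x_1,\dots,x_n)\mapsto\big(x_1+\alpha,\ x_2+\varphi_2(x_1),\ \dots,\ x_n+\varphi_n(x_1,\dots,x_{n-1})\big)
\end{equation}
of $\T^n$ satisfies the prime number theorem.
\end{COR}

Next let $G$ be a connected, simply connected nilpotent Lie group with a lattice $\Gamma$, and let $A:\T\to G$ be H\"older continuous. On $\T\times\Nil$ consider
\begin{equation}\label{Sdef}
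S:(t,\Gamma g)\mapsto(t+\alpha,\ \Gamma gA(t)).
\end{equation}
Dividing by $[G,G]$ gives a function $\overline A:\T\to\R^r$ and a skew product $\overline S$ on the torus $\T^{1+r}$. The hypotheses need only be checked there.

\begin{COR}\label{nil}
Suppose that $\overline S$ is ergodic for Lebesgue measure, with continuous eigenfunctions and with no nonzero eigenvalue in $\cE$. Then $S$ is uniquely ergodic and satisfies the prime number theorem. In particular, for almost every $(\alpha,a)\in\T\times\R^r$, this holds for all H\"older $A$ such that $\overline A$ is $C^\infty$ with mean $a$.
\end{COR}

Our second theorem concerns the question of optimal smoothness in \cite{KLR}. Write $\omega_\varphi$ for the modulus of continuity of $\varphi:\T\to\T$. We call $\varphi$ \emph{weakly mixing} if every eigenfunction of $T_\varphi$, for Lebesgue measure, depends on $x$ only. An example is $\varphi(x)=x$. For such $\varphi$ and irrational $\alpha$, the map $T_\varphi$ is uniquely ergodic.

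\begin{THM}\label{sharp}
\text{\rm(i)} Let $\alpha\notin\cE$, and let $\varphi$ be weakly mixing with
\[
\omega_\varphi(\delta)=o\big(1/\log(1/\delta)\big)\qquad(\delta\to0).
\]
Then $T_\varphi$ satisfies the prime number theorem.

\text{\rm(ii)} Let $\alpha$ be irrational, let $\varphi$ be continuous and weakly mixing, and let $c>0$. Then there is $\psi:\T\to\R$ with
\[
\omega_\psi(\delta)\le c/\log(1/\delta)\qquad(0<\delta\le1/2)
\]
such that $\varphi+\psi$ is weakly mixing and \eqref{PNT} fails for $T_{\varphi+\psi}$ at the point $(0,0)$.
\end{THM}

Part (ii) shows that the complexity hypothesis cannot be dropped from Theorem \ref{main}. It is a quantitative form of the counterexample in \cite{KLR}, to which the idea of steering one orbit along the primes is due.

The proof of Theorem \ref{main} estimates no bilinear sums along the orbit. In Section 2 we use distality to show that two orbits are almost orthogonal, unless their positions on the Kronecker factor differ by an element of a small set. In Section 3 we use polynomial complexity to show that this orthogonality survives the insertion of a sieve weight, in most short intervals and for all pairs of orbits at once. Consequently, if an orbit were biased along the primes, a few primes near $n$ would almost reveal its position on the Kronecker factor at time $n$. Section 4 shows that this is possible only for eigenvalues in a set of dimension zero. These steps are combined in Section 5. The corollaries are deduced in Section 6, and Theorem \ref{sharp} is proved in Section 7.

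We end the introduction with what is not proved here. We expect that $\cE$ can be replaced by $\mathbb Q/\Z$, but the method does not identify any particular number outside $\cE$. Thus our results do not contain the theorem of \cite{KLR}, whose rotation numbers are Liouville. Nor do they cover flows that are not uniquely ergodic, such as those in the main theorem of \cite{HLW}.

\medskip\noindent
\textbf{Notations.} We put $e(x)=e^{2\pi ix}$, and $\|x\|$ is the distance from $x$ to $\Z$. The symbol $\E_{n\le N}$ denotes the average over $1\le n\le N$. The letters $\mu,\phi,\tau$ denote the M\"obius, Euler and divisor functions, and $1_{\mathcal P}$ is the indicator of the primes. The symbols $O$ and $\ll$ have their usual meaning, and $o(1)$ refers to $N\to\infty$.

\section{Approximations on $C(X)$ and pairs of orbits}

Throughout Sections 2--5, $(X,T)$ is a uniquely ergodic distal flow satisfying \eqref{net}, with continuous eigenfunctions and with no nonzero rational eigenvalue.

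A distal flow is a disjoint union of minimal sets, so $(X,T)$ is minimal. Let $\kappa:X\to Z$ be its maximal equicontinuous factor. Here $Z$ is a compact abelian group with Haar measure $m$, and $\kappa(Tx)=\kappa(x)+\zeta$ for some $\zeta$ generating a dense subgroup. As the eigenfunctions are continuous, $Z$ is also the Kronecker factor of $(X,\rho,T)$. For each nontrivial character $\chi$ of $Z$ we have $\chi(\zeta)=e(\beta_\chi)$, where $\beta_\chi$ is a nonzero eigenvalue.

Disintegrate $\rho=\int\rho_z\,\mathrm dm(z)$ over $Z$, and put $f_Z(z)=\int f\,\mathrm d\rho_z$.

\begin{LEM}\label{approx}
Let $f\in C(X)$ have integral zero and satisfy $|f|\le1/4$. Let $0<\delta<1$. Then $f=f_0+f_1+f_2$, where $f_0$ is a finite linear combination of the $\chi\circ\kappa$ with $\chi$ nontrivial, $f_1$ is Lipschitz, and
\[
|f_1|\le1,\qquad\|(f_1)_Z\|_2^2\le\delta,\qquad|f_2|\le\delta.
\]
\end{LEM}

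\begin{proof}
Convolve $f_Z$ with a suitable nonnegative trigonometric polynomial of integral $1$. This gives a trigonometric polynomial $g$ of mean zero, with $|g|\le1/4$ and $\|f_Z-g\|_2\le\delta/2$. Take $f_0=g\circ\kappa$, and let $f_1$ be a Lipschitz function within $\delta/2$ of $f-f_0$.
\end{proof}

For $\theta\in Z$ define
\[
X^\theta=\{(y,y')\in X^2:\kappa(y')-\kappa(y)=\theta\},\qquad
\rho^\theta=\int_Z\rho_z\times\rho_{z+\theta}\,\mathrm dm(z).
\]
The set $X^\theta$ is compact, carries $\rho^\theta$, and is invariant under $T\times T$. The facts from ergodic theory used in the next proof are collected in Appendix I.

\begin{LEM}\label{UE}
For almost every $\theta$ and every $q\ge1$, the only probability measure on $X^\theta$ invariant under $T^q\times T^q$ is $\rho^\theta$.
\end{LEM}

\begin{proof}
There is no nonzero rational eigenvalue, so $T^q$ is ergodic. If $\lambda$ is a $T^q$-invariant probability measure on $X$, the average of its first $q$ images under $T$ is $\rho$. Hence $\lambda\le q\rho$, and so $\lambda=\rho$. Thus $T^q$ is uniquely ergodic. It is also distal, with the same Kronecker factor as $T$. We may therefore assume that $q=1$.

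By Lemma \ref{structure}(i), we may assume that $\rho^\theta$ is ergodic. Let $\lambda$ be an invariant probability measure on $X^\theta$. Both its marginals equal $\rho$. Let $(Y_\xi)$ be the tower of Lemma \ref{structure}(ii). We show by transfinite induction that $\lambda$ and $\rho^\theta$ have the same image on $Y_\xi\times X$.

For $Y_1=Z$, both images are the law of $(\kappa(y')-\theta,y')$, where $y'$ has law $\rho$. The claim passes to limit ordinals. Suppose that it holds for $\xi$, and write $Y_{\xi+1}=Y_\xi\times K/K_0$. Under $\rho^\theta$, the points $y$ and $y'$ are conditionally independent given $\kappa(y)$, which is a function on $Y_\xi$. Hence the image of $\rho^\theta$ on $Y_{\xi+1}\times X$ is the product of its image on $Y_\xi\times X$ with Haar measure on $K/K_0$. This product is ergodic, being a factor of $\rho^\theta$. By Lemma \ref{lift} it equals the image of $\lambda$.

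The tower ends at $X$, so $\lambda=\rho^\theta$.
\end{proof}

Given $f\in C(X)$ and $y,y'\in X$, we write
\[
F_{y,y'}(h)=f(T^hy)\overline{f(T^hy')}.
\]

\begin{PROP}\label{orth}
Let $f\in C(X)$ satisfy $|f|\le1$ and $\|f_Z\|_2^2\le\delta$. Let $Q\ge1$ be an integer, and let $\varepsilon>0$. There is a closed set $\Theta=-\Theta\subset Z$ with $m(\Theta)\le\varepsilon$ such that the following holds for all large $H$. If $\kappa(y')-\kappa(y)\notin\Theta$, then
\[
|\E_{h\le H}F_{y,y'}(h)|\le\delta+\varepsilon,\qquad
|\E_{h\le H}u(h)F_{y,y'}(h)|\le\varepsilon
\]
for every $u:\Z\to[-1,1]$ of period at most $Q$ and mean zero.
\end{PROP}

\begin{proof}
The function
\[
c(\theta)=\int f\otimes\overline f\,\mathrm d\rho^\theta=\int_Zf_Z(z)\overline{f_Z(z+\theta)}\,\mathrm dm(z)
\]
is continuous, and $|c|\le\delta$. Put $P=Q!$. Let $\Theta_L$ be the set of $\theta$ for which some $(y,y')\in X^\theta$ satisfies
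\[
|\E_{j\le L}F_{y,y'}(Pj)-c(\theta)|\ge\varepsilon/2.
\]
It is the image of a compact subset of $X^2$, so it is closed. Ergodic averages converge uniformly in a uniquely ergodic flow. By Lemma \ref{UE} we can therefore fix $L$ with $m(\Theta_L)\le\varepsilon/2$. Take $\Theta=\Theta_L\cup(-\Theta_L)$.

Let $(y,y')\in X^\theta$ with $\theta\notin\Theta$. Since $X^\theta$ is invariant, the average of $F_{y,y'}$ over any progression of difference $P$ and length $L$ is within $\varepsilon/2$ of $c(\theta)$. The function $u$ is constant on such a progression. So on any $PL$ consecutive integers, the averages of $F_{y,y'}$ and $uF_{y,y'}$ have moduli at most $\delta+\varepsilon/2$ and $\varepsilon/2$. The proposition follows for $H\ge2PL/\varepsilon$.
\end{proof}

\section{The enveloping sieve and polynomial complexity}

Let $N$ be large. With $D$ as in \eqref{net}, put
\begin{equation}\label{param}
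k=4D,\qquad C=20k,\qquad R=N^{1/C},\qquad H=2^{\lfloor(\log N)^{1/3}\rfloor}.
\end{equation}
Implied constants in this section may depend on $D$. We use Selberg's sieve as a majorant for the primes, following Ramar\'e--Ruzsa \cite{RR} and Green--Tao \cite{GT06}.

Let $u_p(n)=-1$ if $p\mid n$, and $u_p(n)=1/(p-1)$ otherwise. For square-free $q$ put
\begin{equation}\label{uq}
u_q(n)=\prod_{p\mid q}u_p(n)=\frac{\mu(q)}{\phi(q)}\sum_{\substack{a\bmod q\\(a,q)=1}}e(an/q).
\end{equation}
Then $|u_q|\le1$, and $u_q$ has mean zero for $q>1$. All sums involving $u_q$ are restricted to square-free $q$. Define
\[
V=\sum_{q\le R}\frac{\mu^2(q)}{\phi(q)},\qquad
\nu(n)=\frac1V\Big(\sum_{q\le R}u_q(n)\Big)^2.
\]
At a prime $n>R$ we have $\nu(n)=V\ge\log R$. Hence
\begin{equation}\label{major}
1_{\mathcal P}(n)\log N\le C\nu(n)\qquad(n>R).
\end{equation}

\begin{LEM}\label{expand}
We have $\nu=\sum_{q\le R^2}w(q)u_q$, where $w(1)=1$ and $|w(q)|\le\tau(q)^2$.
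\end{LEM}

\begin{proof}
Expand the square, and use the identity
\[
u_p^2=\frac1{p-1}-\frac{p-2}{p-1}\,u_p.
\]
A term in $u_q$ arises from $u_{acl}u_{bcl}$ with $abc=q$ and $abcl$ square-free. Its coefficient has modulus at most $1/\phi(l)$, and equals $1/\phi(l)$ if $q=1$. There are at most $\tau(q)^2$ choices of $(a,b,c)$, and $l\le R$.
\end{proof}

The next lemma is a form of the fundamental lemma of Montgomery and Vaughan \cite{MV}.

\begin{LEM}\label{fund}
Let $q_1,\dots,q_t$ be square-free, with least common multiple $q$. Suppose that every prime factor of $q$ divides at least two of them. If $g_i$ has period $q_i$, then
\[
\sum_{n\bmod q}\prod_i|g_i(n)|\le\prod_i\Big(\sum_{n\bmod q_i}|g_i(n)|^2\Big)^{1/2}.
\]
\end{LEM}

\begin{proof}
Regard the residues $n_p$ of $n$ modulo the primes $p\mid q$ as independent variables. Fix $p$ and sum over $n_p$ first. Apply Cauchy's inequality to two of the factors involving $n_p$, and bound each remaining such factor by its $\ell^2$-norm in $n_p$. This replaces every $g_i$ with $p\mid q_i$ by its $\ell^2$-norm in $n_p$. Repeat with the other primes.
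\end{proof}

Write $\nu_{Q,Q'}=\sum_{Q<q\le Q'}w(q)u_q$.

\begin{LEM}\label{moment}
Let $2\le Q<Q'\le R^2$ and $1\le L\le Q$. For any sequence $F$ with $|F|\le1$,
\[
\E_{n\le2N}\big|\E_{h\le L}\,\nu_{Q,Q'}(n+h)F(h)\big|^{2k}\ll L^{-k}(\log Q')^{81^k}.
\]
\end{LEM}

\begin{proof}
Put $g_q(n)=\E_{h\le L}u_q(n+h)F(h)$. For $q>Q$, Parseval's identity, \eqref{uq} and Cauchy's inequality give
\begin{align*}
\sum_{n\bmod q}|g_q(n)|^2
&\le\frac{q^2}{\phi(q)^2L^2}\sum_{b\bmod q}\Big|\sum_{\substack{h\le L\\h\equiv b\bmod q}}F(h)\Big|^2\\
&\le\frac{q^2}{\phi(q)^2}\Big(\frac1q+\frac1L\Big)\le\frac{2\tau(q)^2}{L}.
\end{align*}
Expand the $2k$-th power as a sum over $q_1,\dots,q_{2k}$. Each product of the functions $g_{q_i}$ and their conjugates is bounded by $1$ and has period at most $R^{4k}$. Also $\sum_q|w(q)|\ll R^3$. Replacing each average over $n\le2N$ by the mean over a period therefore costs $O(R^{10k}/N)=O(N^{-1/2})$ in all. This is acceptable, since $L^k\le N^{1/10}$.

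If a prime $p$ divides exactly one $q_i$, the mean vanishes, as one sees by averaging over $n_p$ first. By Lemmas \ref{expand} and \ref{fund}, the other terms contribute at most
\[
\Big(\frac2L\Big)^k\sum_{q_1,\dots,q_{2k}\le Q'}\frac{\prod_i\mu^2(q_i)\tau(q_i)^3}{[q_1,\dots,q_{2k}]}
\le\Big(\frac2L\Big)^k\prod_{p\le Q'}\Big(1+\frac{9^{2k}}p\Big).
\]
Mertens' estimate completes the proof.
\end{proof}

We can now discard the large moduli, for all pairs of orbits at once. Each range of moduli is tested on intervals of a matching length.

\begin{PROP}\label{transfer}
Let $f$ be Lipschitz with $|f|\le1$. If $Q$ is a power of $2$ with $2\le Q\le H$, then
\[
\E_{n\le N}\sup_{y,y'\in X}\big|\E_{h\le H}\,\nu_{Q,R^2}(n+h)F_{y,y'}(h)\big|\ll_fQ^{-1/5}.
\]
\end{PROP}

\begin{proof}
Split $(Q,R^2]$ into the ranges $(L,2L]$ with $L=Q,2Q,\dots,H/2$, and the range $(H,R^2]$. Let $(L,L']$ be one of these, and put
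\[
M_L(n)=\sup_{y,y'}\big|\E_{h\le L}\,\nu_{L,L'}(n+h)F_{y,y'}(h)\big|.
\]
By \eqref{net}, we can move $y$ and $y'$ into $X_L$ while changing $F_{y,y'}(h)$ by $O_f(1/L)$ for $h\le L$. Hence
\begin{align*}
M_L(n)\ll_f{}&\Big(\sum_{y,y'\in X_L}\big|\E_{h\le L}\,\nu_{L,L'}(n+h)F_{y,y'}(h)\big|^{2k}\Big)^{1/(2k)}\\
&+\frac1L\,\E_{h\le L}|\nu_{L,L'}(n+h)|.
\end{align*}
Apply H\"older's inequality and Lemma \ref{moment}, with length $L$ for the first term and length $1$ for the second. We obtain
\[
\E_{n\le N+H}M_L(n)\ll_f\big(L^{D/k-1/2}+L^{-1}\big)(\log L')^{81^k}\ll L^{-1/4}(\log L')^{81^k}.
\]
The right side is $\ll L^{-1/5}$ in every range, because $H$ exceeds any fixed power of $\log N$.

Now $L$ divides $H$, and a translate of $F_{y,y'}$ is again of this form. So the range $(L,L']$ contributes at most $(L/H)\sum_{0\le j<H/L}M_L(n+jL)$ to the supremum in the proposition. It remains to average over $n$ and sum over $L$.
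\end{proof}

\section{Local patterns of primes and the exceptional set}

Let $\cN=\{\lfloor e^{\sqrt j}\rfloor:j\ge100\}$. The ratio of consecutive elements of $\cN$ tends to $1$, so it suffices to prove \eqref{PNT} along $\cN$. Moreover, $\sum_{N\in\cN}N^{-\sigma}<\infty$ for all $\sigma>0$. By the definition of Hausdorff measure, this has the following consequence.

\begin{LEM}\label{dim}
For $N\in\cN$, let $U_N\subset\T$ be covered by $N^{\sigma+o(1)}$ arcs of length $2/N$. Then the set of points lying in infinitely many $U_N$ has Hausdorff dimension at most $\sigma$.
\end{LEM}

We also need the large sieve inequality \cite[Chapter 7]{IK}: if the points $\beta_i\in\T$ are $1/N$-separated, then
\begin{equation}\label{LS}
\sum_i\Big|\sum_{n\le N}a_ne(n\beta_i)\Big|^2\le2N\sum_{n\le N}|a_n|^2.
\end{equation}

Let $H$ be as in \eqref{param}; it does not depend on the flow. Put
\[
s=\lfloor(\log N)^{1/2}\rfloor,\qquad P_n=\{1\le h\le H:n+h\text{ is prime}\}.
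\]
Choose $n\le N$ uniformly at random. Then choose a \emph{pattern} $\bh=(h_1,\dots,h_s)$, whose entries are independent and uniform in $P_n$. If $P_n$ is empty, take $\bh=(0,\dots,0)$. Let $\Pr(n,\bh)$ be the resulting law. The number $J$ of possible patterns satisfies $J\le H^s+1=N^{o(1)}$. Define
\[
\Delta_N(\beta)=\sum_{\bh}\Big|\sum_{n\le N}\Pr(n,\bh)e(n\beta)\Big|.
\]
Let $\cE_1$ be the set of $\beta$ such that $\Delta_N(\beta)\ge1/\log N$ for infinitely many $N\in\cN$.

For Theorem \ref{sharp} we need a second set. Put
\[
r_N(h,\beta)=\E_{n\le N}1_{\mathcal P}(n)1_{\mathcal P}(n+h)e(n\beta).
\]
Let $\cE_2(\varepsilon)$ be the set of $\alpha$ such that, for infinitely many $N\in\cN$,
\begin{equation}\label{E2}
|r_N(h,j\alpha)|\ge N^{-2\varepsilon}\quad\text{for some }1\le h\le\log^2N,\ \ 1\le|j|\le N^\varepsilon.
\end{equation}
Put $\cE_2=\bigcap_{l\ge1}\cE_2(1/l)$, and finally
\[
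\cE=\{\beta\in\T:\ j\beta\in\cE_1\cup\cE_2\cup\{0\}\text{ for some integer }j\ne0\}.
\]

\begin{PROP}\label{small}
The set $\cE$ has Hausdorff dimension zero.
\end{PROP}

\begin{proof}
Let the $\beta_i$ be $1/N$-separated. Since $\Pr(n,\bh)\le1/N$, Cauchy's inequality and \eqref{LS} give
\[
\sum_i\Delta_N(\beta_i)^2\le2NJ\sum_{n,\bh}\Pr(n,\bh)^2\le2J.
\]
So the set where $\Delta_N\ge1/\log N$ is covered by at most $2J\log^2N$ arcs of length $2/N$. By Lemma \ref{dim}, $\cE_1$ has dimension zero.

Similarly, for each $h$, the set where $|r_N(h,\cdot)|\ge N^{-2\varepsilon}$ is covered by at most $2N^{4\varepsilon}$ such arcs. The preimage of an arc under multiplication by $j$ consists of $|j|$ arcs of no greater length. Hence the $\alpha$ satisfying \eqref{E2} are covered by $O(N^{6\varepsilon}\log^2N)$ arcs. Thus $\cE_2(\varepsilon)$ has dimension at most $6\varepsilon$, and $\cE_2$ has dimension zero. Finally, $\cE$ is a countable union of affine images of sets of dimension zero.
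\end{proof}

\begin{PROP}\label{indep}
Suppose that $(X,T)$ has no nonzero eigenvalue in $\cE$. Fix a closed set $\Theta\subset Z$ and an integer $r\ge1$. For each pattern $\bh$, let $B_\bh$ be a union of at most $r$ translates of $\Theta$. Then, as $N\to\infty$ in $\cN$,
\[
\Pr(z+n\zeta\in B_\bh)\le r\,m(\Theta)+o(1),
\]
uniformly in $z\in Z$ and in the choice of the sets $B_\bh$.
\end{PROP}

\begin{proof}
Given $\varepsilon>0$, choose a real trigonometric polynomial $g\ge1_\Theta$ on $Z$ with $\int g\,\mathrm dm\le m(\Theta)+\varepsilon$. The indicator of $B_\bh$ is at most a sum of $r$ translates of $g$, which depend only on $\bh$. Expanding $g$ in characters, we bound the probability by
\[
r\big(m(\Theta)+\varepsilon\big)+r\sum_{\chi\ne1}|\widehat g(\chi)|\,\Delta_N(\beta_\chi).
\]
The sum is finite, and each term tends to zero since $\beta_\chi\notin\cE_1$.
\end{proof}

\section{Theorem \ref{main} for general distal flows}

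Assume now that $(X,T)$ has no nonzero eigenvalue in $\cE$. The heart of the matter is the function $f_1$ of Lemma \ref{approx}. Given $0<\eta<1$, and with $C$ as in \eqref{param}, set
\begin{equation}\label{consts}
\gamma=\frac{\eta}{6C},\qquad\delta=\frac{\eta^2\gamma^2}{12C^2},\qquad r=\lfloor1/\delta\rfloor.
\end{equation}

\begin{PROP}\label{core}
Let $f$ be Lipschitz, with $|f|\le1$ and $\|f_Z\|_2^2\le\delta$. Then
\[
\limsup_{N\in\cN}\ \sup_{x\in X}\ \frac{\log N}N\Big|\sum_{p\le N}f(T^px)\Big|\le5C\eta.
\]
\end{PROP}

\begin{proof}
For $n\le N$ and $y\in X$ put
\[
\varpi_n=\frac{|P_n|\log N}H,\qquad a_n(y)=\frac1{|P_n|}\sum_{h\in P_n}f(T^hy),
\]
with $a_n=0$ if $P_n$ is empty. Then
\begin{equation}\label{local}
\frac{\log N}N\sum_{p\le N}f(T^px)=\E_{n\le N}\,\varpi_na_n(T^nx)+O\Big(\frac{H\log N}N\Big).
\end{equation}

We first remove the intervals on which the sieve behaves badly. For a power of two $Q$, let
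\[
M(n)=\sup_{y,y'}\big|\E_{h\le H}\,\nu_{Q,R^2}(n+h)F_{y,y'}(h)\big|+\big|\E_{h\le H}\,\nu_{Q,R^2}(n+h)\big|.
\]
Apply Proposition \ref{transfer} to $f$ and to the constant $1$. We can thus fix $Q$ so that $\E_{n\le N}M(n)\le\eta\delta$ for all large $N$. Put $W=\sum_{q\le Q}\tau(q)^2$, and let $\Theta$ be given by Proposition \ref{orth} with $\varepsilon=\min(\delta/W,\eta/r)$. Neither $Q$ nor $\Theta$ depends on $N$. By that proposition and Lemma \ref{expand}, for large $N$ we have
\begin{equation}\label{mass}
\E_{h\le H}\,\nu(n+h)\le1+WQ/H+M(n)\le\tfrac32+M(n),
\end{equation}
and, whenever $\kappa(y')-\kappa(y)\notin\Theta$,
\begin{equation}\label{pair}
\big|\E_{h\le H}\,\nu(n+h)F_{y,y'}(h)\big|\le\delta+\varepsilon W+M(n)\le2\delta+M(n).
\end{equation}

Call $n$ \emph{regular} if $n>R$ and $M(n)\le\delta$. The proportion of $n\le N$ with $M(n)>\delta$ is at most $\eta$. By \eqref{major} and \eqref{mass}, we have $\varpi_n\le C(3/2+M(n))$ for $n>R$. So the irregular $n$ contribute at most $2C\eta+o(1)$ to \eqref{local}, and $\varpi_n\le2C$ for regular $n$.

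Next let $n$ be regular with $\varpi_n\ge\eta$. We claim that
\begin{equation}\label{cover}
\{\kappa(y):|a_n(y)|\ge\gamma\}\text{ is covered by at most $r$ translates of }\Theta.
\end{equation}
The argument is that of Hal\'asz and Montgomery for large values. Suppose that $y_1,\dots,y_t$, not necessarily distinct, satisfy $|a_n(y_i)|\ge\gamma$, and that $\kappa(y_i)-\kappa(y_j)\notin\Theta$ for $i\ne j$. By \eqref{major}, for suitable $c_i$ of modulus $1$,
\[
t\eta\gamma\le\sum_ic_i\varpi_na_n(y_i)\le C\,\E_{h\le H}\,\nu(n+h)\Big|\sum_ic_if(T^hy_i)\Big|.
\]
Cauchy's inequality, \eqref{mass} and \eqref{pair} give
\[
t^2\eta^2\gamma^2\le2C^2(2t+3\delta t^2).
\]
By \eqref{consts}, this forces $t\le2/(3\delta)$, and so $t\le r$. Take such a sequence of maximal length. The sets $\kappa(y_i)+\Theta$ then give the cover in \eqref{cover}.

We now show that the cover can be read off from a pattern. Put
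\[
a^\bh(y)=\frac1s\sum_{i\le s}f(T^{h_i}y),
\]
and call $(n,\bh)$ \emph{accurate} if $|a^\bh(y)-a_n(y)|\le\gamma$ for all $y\in X$. Hoeffding's inequality \cite{Hoe} says that the mean of $s$ independent variables in $[-1,1]$ deviates from its expectation by $v$ or more with probability at most $2e^{-sv^2/2}$. Fix $n$ with $P_n\ne\emptyset$, and apply this with $v=\gamma/4$ to the real and imaginary parts of $a^\bh(y)$, for each $y\in X_H$. Outside an event of conditional probability at most
\[
4H^D\exp(-\gamma^2s/32)=o(1),
\]
we have $|a^\bh-a_n|\le\gamma/2$ on $X_H$. By \eqref{net}, the pair $(n,\bh)$ is then accurate if $N$ is large.

For each $\bh$ choose, if possible, one regular $n'$ such that $\varpi_{n'}\ge\eta$ and $(n',\bh)$ is accurate. Let $B_\bh$ be the union of the translates of $\Theta$ that \eqref{cover} provides for $n'$. If there is no such $n'$, let $B_\bh$ be empty.

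Fix $x\in X$. Call $n$ \emph{biased} if it is regular and $\varpi_n|a_n(T^nx)|\ge\eta$. For such $n$ we have $\varpi_n\ge\eta$ and $|a_n(T^nx)|\ge\eta/(2C)=3\gamma$. Suppose in addition that $(n,\bh)$ is accurate. Then some $n'$ was chosen for $\bh$, and
\[
|a_{n'}(T^nx)|\ge|a^\bh(T^nx)|-\gamma\ge|a_n(T^nx)|-2\gamma\ge\gamma.
\]
Hence $\kappa(x)+n\zeta=\kappa(T^nx)\in B_\bh$. By Proposition \ref{indep}, the proportion of biased $n$ is therefore at most
\[
\Pr(\kappa(x)+n\zeta\in B_\bh)+o(1)\le r\,m(\Theta)+o(1)\le\eta+o(1),
\]
uniformly in $x$. So the biased $n$ contribute at most $2C\eta+o(1)$ to \eqref{local}. The remaining regular $n$ contribute at most $\eta$. Adding the three contributions proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The dimension of $\cE$ is given by Proposition \ref{small}. In proving \eqref{PNT} we may assume that $f$ has integral zero and $|f|\le1/4$. Given $\eta$, apply Lemma \ref{approx} with the $\delta$ of \eqref{consts}.

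Vinogradov's theorem \cite{Vin} states that $\sum_{p\le N}e(p\beta)=o(\pi(N))$ for irrational $\beta$. So $f_0$ contributes $o(1)$ to the average in \eqref{PNT}, uniformly in $x$. By Proposition \ref{core}, $f_1$ and $f_2$ contribute at most $5C\eta+\delta+o(1)$ along $\cN$. Since $C$ depends only on the flow, the theorem follows on letting $\eta\to0$.
\end{proof}

\section{Theorem \ref{main} for skew products}

The flows \eqref{Furst} and \eqref{Sdef} are distal and have polynomial complexity; see Appendix II. It remains to prove their unique ergodicity and to find their eigenfunctions.

\begin{proof}[Proof of Corollary \ref{torus}]
By \cite[Theorem 2.1]{Fur61}, every map \eqref{Furst} with $\alpha$ irrational and the $\varphi_j$ as stated is uniquely ergodic. Its invariant measure is Lebesgue measure.

Expand an eigenfunction with eigenvalue $\beta$ as $\sum_lg_l(x_1,\dots,x_{n-1})e(lx_n)$. Each term satisfies the same eigenvalue equation. For $l\ne0$, replace $\varphi_n$ by $\varphi_n-b$, where $lb=\beta$. The $l$-th term is invariant under the new map, which is ergodic by the same theorem. Hence $g_l=0$.

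By induction on $n$, the eigenfunctions are the multiples of the $e(jx_1)$. The nonzero eigenvalues $j\alpha$ lie outside $\cE$, so Theorem \ref{main} applies.
\end{proof}

Let $G=G_1\supset G_2\supset\cdots\supset G_{c+1}=\{\mathrm{id}\}$ be the lower central series. We use the standard fact that $\Gamma\cap G_j$ is cocompact in $G_j$.

\begin{LEM}\label{eigen}
Suppose that $\overline S$ is ergodic. Then every eigenfunction of $S$ for Haar measure, with any eigenvalue including $0$, is lifted from $\overline S$.
\end{LEM}

\begin{proof}
We use induction on $c$, the case $c=1$ being trivial. Let $c\ge2$. The torus $G_c/(\Gamma\cap G_c)$ acts on $\T\times\Nil$ and commutes with $S$. So it suffices to consider an eigenfunction $F\ne0$ such that
\begin{equation}\label{central}
F(t,xg)=e(\xi(g))F(t,x)\qquad(g\in G_c),
\end{equation}
where $\xi:G_c\to\R$ is a continuous homomorphism with integer values on $\Gamma\cap G_c$. If $\xi=0$, we pass to $G/G_c$ and apply the induction hypothesis. We show that $\xi\ne0$ is impossible.

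The commutator $[g,g']=gg'g^{-1}g'^{-1}$, as a map $G\times G_{c-1}\to G_c$, is a homomorphism in each variable, and its values generate $G_c$. A continuous homomorphism $G_{c-1}\to\R$ that vanishes on $\Gamma\cap G_{c-1}$ is zero. Hence, if $\xi\ne0$, there is $\gamma_0\in\Gamma\cap G_{c-1}$ for which
\[
\chi(g)=\xi([g,\gamma_0])
\]
is a nonzero homomorphism $G\to\R$. Note that $\chi(\Gamma)\subset\Z$.

Let $(\gamma_0^v)_{v\in\R}$ be the one-parameter subgroup through $\gamma_0$, and let $U_g$ be right translation by $g$ on $L^2(\Nil)$. On functions that transform as in \eqref{central},
\begin{equation}\label{comm}
U_g^{-1}U_{\gamma_0^v}U_g=e(-v\chi(g))\,U_{\gamma_0^v}.
\end{equation}
Write $F_t=F(t,\cdot)$. The eigenvalue equation reads $U_{A(t)}F_{t+\alpha}=e(\beta)F_t$. As $\alpha$ is irrational, $\|F_t\|_2$ is almost everywhere constant, and we may take it to be $1$.

Let $\sigma_t$ be the spectral measure on $\R$ of $F_t$ for the group $(U_{\gamma_0^v})$, and let $b(t)$ be its least median. By \eqref{comm}, $\sigma_t$ is the translate of $\sigma_{t+\alpha}$ by $-\chi(A(t))$. So the measurable function $b$ satisfies
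\[
b(t+\alpha)-b(t)=\chi(A(t))
\]
almost everywhere. Then $e(\chi(g)-b(t))$ defines a nonconstant invariant function for $\overline S$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{nil}]
By Lemma \ref{eigen}, $S$ is ergodic and has the same eigenfunctions as $\overline S$. It is obtained from the rotation by $c$ successive torus extensions. Each of these becomes a skew product after the choice of a Borel section. Lemma \ref{lift}, applied $c$ times, shows that $S$ is uniquely ergodic. Theorem \ref{main} now applies.

If $\alpha$ is Diophantine and $\overline A$ is $C^\infty$ with mean $a$, Fourier series give a continuous solution of $b(t+\alpha)-b(t)=\overline A(t)-a$. Then $\overline S$ is topologically conjugate to the rotation by $(\alpha,a)$. Since $\cE$ is a null set, for almost every $(\alpha,a)$ no nontrivial integer combination of its coordinates lies in $\cE$.
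\end{proof}

\section{Theorem \ref{sharp} and the critical modulus of continuity}

We use the upper bound sieve for prime pairs \cite[Theorem 3.11]{HR} and an elementary mean value:
\begin{equation}\label{twin}
r_N(h,0)\ll\frac{h}{\phi(h)\log^2N},\qquad\sum_{h\le L}\Big(\frac h{\phi(h)}\Big)^2\ll L.
\end{equation}
Write $\varphi^{(h)}(x)=\sum_{0\le l<h}\varphi(x+l\alpha)$. For weakly mixing $\varphi$, the map $T_\varphi$ is ergodic, and hence uniquely ergodic by Lemma \ref{lift}.

\begin{proof}[Proof of Theorem \ref{sharp}(i)]
It suffices to treat $f(x,y)=e(ax+by)$ with $a,b\in\Z$, and to take $N\in\cN$. The case $b=0$ follows from Vinogradov's theorem, so let $b\ne0$. Then
\[
(f\circ T_\varphi^h)\overline f=c_h(x):=e\big(ah\alpha+b\varphi^{(h)}(x)\big).
\]
Put $\sigma(h)=\int_\T c_h$. The function $f$ is orthogonal to all eigenfunctions, so Wiener's lemma gives $\E_{h\le L}|\sigma(h)|^2\to0$ as $L\to\infty$.

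Choose $\varepsilon>0$ with $\alpha\notin\cE_2(\varepsilon)$. Fix $B\ge1$, and put $L=\lfloor B\log N\rfloor$ and $M=\lfloor N^\varepsilon\rfloor$. For $h\le L$, the Fej\'er mean of $c_h$ of degree $M$ differs from $c_h$ by
\[
\ll|b|L\,\omega_\varphi(M^{-1/2})+M^{-1/2}=o(1).
\]
Its constant coefficient is $\sigma(h)$, and its other coefficients have modulus at most $1$. Since \eqref{E2} fails for large $N\in\cN$, we obtain
\[
\E_{n\le N}1_{\mathcal P}(n)1_{\mathcal P}(n+h)c_h(x+n\alpha)=\big(\sigma(h)+o(1)\big)r_N(h,0)+O(N^{-\varepsilon}),
\]
uniformly in $x$ and in $1\le h\le L$. Van der Corput's inequality and \eqref{twin} now give
\begin{align*}
\Big|\frac{\log N}N\sum_{p\le N}f(T_\varphi^p(x,y))\Big|^2
&\ll\frac{\log N}L+\E_{h\le L}\frac{h}{\phi(h)}|\sigma(h)|+o(1)\\
&\ll\frac1B+o(1).
\end{align*}
The implied constant is absolute, and $B$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}(ii)]
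Let $0<b<1/4$ be small. Choose large denominators $N_1<N_2<\cdots$ of convergents of $\alpha$, with $\log N_{i+1}\ge N_i^2$. We construct $\psi=\sum_i\psi_i$ inductively. At stage $i$, write $N=N_i$ and $\ell=\lfloor c_0\log N\rfloor$, where $c_0>0$ is a small absolute constant.

Let $P$ be the set of primes $p\in(\ell,N-\ell)$ with no other prime in $[p-\ell,p+\ell]$. By \eqref{twin}, $|P|\ge\pi(N)/2$ if $c_0$ is small enough. For signs $\epsilon_p$ to be chosen, put
\[
v(n)=b\sum_{p\in P}\epsilon_p\max\Big(0,1-\frac{2|n-p|}\ell\Big),\qquad
\Lambda(x)=\max(0,1-N^2\|x\|).
\]
The summands of $v$ have disjoint supports inside $(0,N)$, so $|v(n+1)-v(n)|\le2b/\ell$. Also $v(p)=b\epsilon_p$ for $p\in P$, and $v$ vanishes at all other primes. Define $g_i(x)=\sum_nv(n)\Lambda(x-n\alpha)$ and
\[
\psi_i(x)=g_i(x+\alpha)-g_i(x)=\sum_{0\le n<N}\big(v(n+1)-v(n)\big)\Lambda(x-n\alpha).
\]
The points $n\alpha$ with $0\le n<N$ are $1/(2N)$-separated, so the terms of the last sum have disjoint supports. Hence $\psi_i^{(n)}(0)=v(n)$ for $n\le N$, and
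\begin{equation}\label{psi}
\|\psi_i\|_\infty\ll\frac b{\log N_i},\qquad
\omega_{\psi_i}(\delta)\ll\frac b{\log N_i}\min(1,N_i^2\delta).
\end{equation}

Put $z_p=e\big((\varphi+\psi_1+\dots+\psi_{i-1})^{(p)}(0)\big)$. Then
\[
\sum_{p\le N}z_pe(v(p))=\Sigma+\sqrt{-1}\,\sin(2\pi b)\sum_{p\in P}\epsilon_pz_p,
\]
where $\Sigma$ does not depend on the signs. Taking the signs of the real parts of the $z_p$, or those of the imaginary parts, we can make the last sum at least $|P|/2$ in modulus. Reversing all the signs if necessary, we make the left side at least $\sin(2\pi b)\pi(N)/4$ in modulus. This completes stage $i$.

By \eqref{psi}, the later stages change $\psi^{(p)}(0)$ by $O(1/N_i)$ for $p\le N_i$. So for $f(x,y)=e(y)$,
\[
\liminf_{i\to\infty}\frac1{\pi(N_i)}\Big|\sum_{p\le N_i}f\big(T_{\varphi+\psi}^p(0,0)\big)\Big|\ge\frac{\sin(2\pi b)}4>0.
\]
Summing \eqref{psi} separately over $N_i\ge\delta^{-1/4}$ and $N_i<\delta^{-1/4}$ gives
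\[
\omega_\psi(\delta)\ll b/\log(1/\delta)+b\delta^{1/2}.
\]
This yields the required bound if $b$ is small in terms of $c$.

Finally, $g_i$ is supported on a set of measure at most $2/N_i$. So $g=\sum_ig_i$ is almost everywhere a finite sum, and $\psi(x)=g(x+\alpha)-g(x)$ almost everywhere. The map $(x,y)\mapsto(x,y+g(x))$ is a measurable isomorphism from $T_\varphi$ to $T_{\varphi+\psi}$. Hence $\varphi+\psi$ is weakly mixing. Since $f$ has integral zero, \eqref{PNT} fails.
\end{proof}

\section{Appendix I: preliminaries on isometric extensions}

Let $(Y,\sigma,U)$ be a measure-preserving system. Let $K$ be a compact metrizable group with a closed subgroup $K_0$, and let $a:Y\to K$ be measurable. The map
\[
U_a(y,u)=(Uy,\,a(y)u)
\]
of $Y\times K/K_0$ preserves the product $\widetilde\sigma$ of $\sigma$ with Haar measure. The resulting system is called an \emph{isometric extension} of $Y$.

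The following facts are classical. For (i), see \cite[Section 3.2]{HK}. Part (ii) combines the structure theorem of Furstenberg \cite{Fur63} with its measurable form, due to Parry \cite{Par} and Zimmer \cite{Zim}; see also \cite[Chapter 10]{Gla}.

\begin{LEM}\label{structure}
Let $\rho$ be an ergodic measure of a minimal distal flow $(X,T)$, and let $Z$ be its Kronecker factor.

\text{\rm(i)} The measure $\rho^\theta$ of Section 2 is ergodic under $T\times T$ for almost every $\theta\in Z$.

\text{\rm(ii)} There is an increasing family of measurable factors $Y_\xi$, indexed by the ordinals from $1$ up to some countable ordinal, which begins with $Y_1=Z$ and ends with $X$. Each $Y_{\xi+1}$ is an isometric extension of $Y_\xi$. At a limit ordinal, $Y_\xi$ is generated by the earlier factors.
\end{LEM}

The next lemma goes back to Furstenberg \cite{Fur61}. We include a proof that covers homogeneous fibres.

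\begin{LEM}\label{lift}
If $\widetilde\sigma$ is ergodic, then it is the only $U_a$-invariant probability measure that projects to $\sigma$.
\end{LEM}

\begin{proof}
Let $\lambda$ be such a measure. Let $g\ge0$ be a continuous class function on $K$ of integral $1$, and define $\lambda_g$ by
\[
\int F\,\mathrm d\lambda_g=\iint g(k)F(y,ku)\,\mathrm dk\,\mathrm d\lambda(y,u).
\]
The substitution $k\mapsto a(y)^{-1}ka(y)$ shows that $\lambda_g$ is $U_a$-invariant. Also $\lambda_g\le\|g\|_\infty\widetilde\sigma$, so $\lambda_g=\widetilde\sigma$ by ergodicity. Now let $g$ run through an approximate identity, and take $F(y,u)=F_1(y)F_2(u)$ with $F_1$ bounded and $F_2$ continuous. This gives $\lambda=\widetilde\sigma$.
\end{proof}

\section{Appendix II: the distality and complexity of skew products}

For the Heisenberg group and smooth $A$, the distality below was proved in \cite{HLW}.

\begin{PROP}
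The flows \eqref{Furst} and \eqref{Sdef} are distal and have polynomial complexity.
\end{PROP}

\begin{proof}
Each flow is built from a rotation in finitely many steps. At each step, a torus acts freely and continuously, commutes with the map, and has the preceding flow as its quotient. Consider two distinct points. If they have distinct images in the quotient, their orbits stay apart by induction. Otherwise their orbits differ by a fixed nontrivial element of the torus, and they stay apart by compactness. This proves distality.

For \eqref{Furst}, induction on $j$ shows that the $j$-th coordinate of $T^h$ has Lipschitz constant $O(L^{j-1})$ for $0\le h\le L$. So a grid whose spacing is a small multiple of $L^{-n}$ can serve as $X_L$.

For \eqref{Sdef}, give $G$ a left-invariant Riemannian metric $d_G$, and give $\Nil$ the quotient metric. Right translation by $g$ has Lipschitz constant $\|\mathrm{Ad}(g^{-1})\|$. In a suitable basis, all the matrices $\mathrm{Ad}(g)$ are unipotent and triangular. So this constant is $O(L^{\dim G})$ when $g$ is a product of at most $L$ values of $A$. Put
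\[
A_h(t)=A(t)A(t+\alpha)\cdots A(t+(h-1)\alpha),
\]
and let $\vartheta$ be the H\"older exponent of $A$. Changing one factor at a time, we find for $0\le h\le L$ that
\[
d_G\big(gA_h(t),g'A_h(t')\big)\ll L^{\dim G}\big(d_G(g,g')+L\|t-t'\|^\vartheta\big).
\]
Hence a net in $\T\times\Nil$, whose spacing is a fixed negative power of $L$, can serve as $X_L$.
\end{proof}

\end{document}
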